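\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[pdfpagemode=UseNone,pdfstartview=FitH]{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\numberwithin{equation}{section}

\title[Uniqueness of gravity waves]{Uniqueness of higher critical points in the free boundary problem for gravity waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35R35, 76B15, 76B25, 45G10}
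\keywords{Bernoulli free boundary problem, higher critical points, Stokes waves, solitary waves, Nekrasov's equation, uniqueness, nondegeneracy}

\begin{document}

\begin{abstract}
Steady gravity waves are non-minimizing critical points of an Alt--Caffarelli functional, and their Morse indices are unbounded. We prove that they are nevertheless determined by one number, the speed of the fluid at the crest. This holds for irrotational periodic waves with one crest per period, at every finite or infinite conformal depth, and for solitary waves. Equivalently, the positive solution of Nekrasov's equation is unique for every value of the parameter. The singular wave of greatest height is included. The periodic waves of a given depth form a single curve from the uniform stream to the highest wave, analytic between its endpoints and without secondary bifurcation. We deduce that in deep water the wave speed has infinitely many maxima and minima along this curve, and that the crest of an almost highest wave has a universal shape, as predicted by Longuet-Higgins and Fox.
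\end{abstract}

\maketitle

\section{Introduction}\label{sec: intro}

The variational theory of the Bernoulli problem, founded by Alt and Caffarelli \cite{AC}, was for a long time a theory of minimizers. Jerison and Perera \cite{JP1,JP2} began to extend it to higher critical points by constructing a nondegenerate mountain pass solution of a plasma problem. The regularity of non-minimizing solutions is now much better understood (see \cite{KW1,CFFS,FS,LZ}). Far less is known about how many such solutions there are and how they fit together, because the comparison principles that settle these questions for stable solutions no longer apply (see \cite{HO}).

The oldest higher critical points are steady water waves. The stream function $\psi$ of a two-dimensional irrotational wave is a critical point of
\[
J(\psi) = \int \left[\frac12\, |\nabla \psi|^2 + g\, (-y)_+\, \chi_{\set{\psi > 0}}\right] dx\, dy,
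\]
where $g$ is gravity and $\psi$ is constant on the horizontal bed. Thus
\begin{equation} \label{eq: physical}
\Delta \psi = 0 \quad \text{in } \set{\psi > 0}, \qquad |\nabla \psi|^2 + 2gy = 0 \quad \text{on } \partial \set{\psi > 0}.
\end{equation}
Waves are saddle points of $J$, since $\psi_x$ is a Jacobi field that changes sign. Minimax approaches were developed by Garabedian \cite{Ga} and by Kriventsov and Weiss \cite{KW2}. Plotnikov \cite{Pl} and Buffoni, Dancer and Toland \cite{BDT} showed that the Morse index tends to infinity as a wave approaches its greatest height.

Here we classify all these critical points that have one crest per period, or one crest in all. Take the complex potential $\zeta = s + it$, with $t = -\psi$, as the independent variable, and write $z = x + iy$ and
\[
\frac{d\zeta}{dz} = e^{\omega}, \qquad \omega = \tau + i\theta, \qquad q = e^\tau.
\]
Then $q$ is the speed of the fluid and $\theta$ is the angle by which a streamline descends. The function $\omega$ is holomorphic in
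\[
\Sigma = \set{s + it : -d < t < 0},
\]
where the conformal depth $d$ is the flux. Put a crest at $s = 0$ and the next trough at $s = L$. We choose units in which $3g = 1$ and consider three cases:
\[
\begin{array}{lll}
\text{periodic:} & L = \pi,\ 0 < d \le \infty, & \nu_* = \tfrac13 \tanh d;\\[3pt]
\text{solitary:} & L = \infty,\ d = 1, & \nu_* = \tfrac13;\\[3pt]
\text{entire:} & L = d = \infty, & \nu_* = \infty.
\end{array}
\]
The last case describes blow-ups at a crest. We write $f(s)$ for the value $f(s,0)$ of a function on the top of $\Sigma$.

\begin{definition} \label{def: wave}
A \emph{wave} is a holomorphic function $\omega = \tau + i\theta$ in $\Sigma$ with the following properties.
\begin{enumerate}
\item[(i)] $\omega(-\bar\zeta) = \overline{\omega(\zeta)}$. If $L = \pi$, then $\omega$ is $2\pi$-periodic. If $d < \infty$, then $\omega$ is continuous up to the bottom $t = -d$ and real there.
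\item[(ii)] $0 \le \theta \le \pi/2$ for $0 < s < L$, and $\theta \not\equiv 0$.
\item[(iii)] $q = e^\tau$ is continuous in $\overline\Sigma$, and $\omega$ is smooth up to the boundary wherever $q > 0$.
\item[(iv)] For $t = 0$ and $0 < s < L$ we have $q > 0$ and
\begin{equation} \label{eq: Bernoulli}
(q^3)_s = \sin \theta.
\end{equation}
\end{enumerate}
The \emph{crest parameter} of the wave is $\nu = q(0)^3 \ge 0$.
\end{definition}

Equation \eqref{eq: Bernoulli} is the derivative of the free boundary condition in \eqref{eq: physical}. A wave with $\nu = 0$ has a stagnation point at the crest and is called a highest wave. In the periodic case the problem takes the form of Nekrasov's equation
\begin{equation} \label{eq: Nekrasov}
\theta = \cT \left[\frac{\sin \theta}{3\left(\nu + \int_0^s \sin \theta\right)}\right], \qquad \cT \sin ns = \frac{\tanh nd}{n}\, \sin ns,
\end{equation}
whose traditional parameter is $\mu = 1/\nu$; see Toland's survey \cite{To2}.

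\begin{definition} \label{def: nondegenerate}
Let $\omega$ be a periodic wave with $\nu > 0$. A \emph{linearized solution} is a bounded holomorphic function $W = \sigma + i\varphi$ in $\Sigma$, smooth up to the boundary, that has the symmetries (i) and satisfies
\begin{equation} \label{eq: linearized}
3\, (q^3 \sigma)_s = \varphi \cos \theta \quad \text{on } t = 0.
\end{equation}
The wave is \emph{nondegenerate} if $W = 0$ is the only linearized solution with $\sigma(0) = 0$.
\end{definition}

\begin{theorem} \label{thm: main}
Fix one of the three cases, and in the periodic case fix $d \in (0,\infty]$.

a) For each $\nu \in [0,\nu_*)$ there is exactly one wave $\omega_\nu$ with crest parameter $\nu$. There are no other waves.

b) $\omega_\nu$ depends continuously on $\nu \in [0,\nu_*)$, in the sense of smooth convergence on compact subsets of $\overline\Sigma$ that contain no crest. In the periodic and solitary cases it tends to a uniform stream as $\nu \nearrow \nu_*$.

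c) In the periodic case, $\omega_\nu$ is nondegenerate for every $\nu \in (0,\nu_*)$. The map $\nu \mapsto \theta_\nu$ is real analytic from $(0,\nu_*)$ into the odd $2\pi$-periodic $C^1$ functions, and near its graph \eqref{eq: Nekrasov} has no other solutions.
\end{theorem}

A periodic wave in deep water has speed $c = \lim_{t \to -\infty} q$ and wavenumber $k = c$. Its dimensionless speed is therefore given by $c^2 k/g = 3c^3$.

\begin{corollary} \label{cor: main}
a) In deep water, the speed $c(\nu)$ of the periodic wave $\omega_\nu$ has infinitely many strict local maxima and minima, accumulating at $\nu = 0$.

b) In the periodic and solitary cases, $\omega_\nu(\nu\zeta) - \frac13 \log \nu$ converges as $\nu \searrow 0$, smoothly on compact subsets of $\set{t \le 0}$, to the entire wave with crest parameter $1$.

c) Every highest periodic wave in deep water is convex between its crests.
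\end{corollary}

The existence of the waves in Theorem \ref{thm: main} is due to Keady and Norbury \cite{KN}, Toland \cite{To1}, McLeod \cite{Mc}, and Amick and Toland \cite{AT1,AT2}. Uniqueness is classical for waves of small amplitude. Beyond that range, the results known to us for periodic or solitary waves concern deep water. Kobayashi gave computer-assisted proofs of uniqueness for $3 < \mu \le 170$ \cite{Ko1} and for the highest wave \cite{Ko2}; see also the local result of Fraenkel and Harwin \cite{FH}. The entire wave with $\nu = 0$ is the Stokes corner $e^{3\omega} = i\zeta/2$, whose uniqueness is the key step in the proof of the Stokes conjecture by Amick, Fraenkel and Toland \cite{AFT}. Our proof covers all amplitudes and all depths, and it does not use a computer.

The choice of parameter matters: Plotnikov \cite{Pl} showed that a solitary wave is not determined by its Froude number. In the periodic case the sign condition (ii) matters too, because of subharmonic bifurcation \cite{BDT}. Smooth solitary waves, on the other hand, are automatically symmetric and monotone \cite{CrS,KLW}, so the theorem classifies all of them.

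Parts a) and b) of the corollary confirm predictions of Longuet-Higgins and Fox \cite{LF1,LF2}. The growth of the Morse index was known to force infinitely many turning points or bifurcation points \cite{BDT}, and our nondegeneracy result decides this alternative. Convergence along subsequences in b) goes back to McLeod \cite{Mc}. Part c) follows from uniqueness and the theorem of Plotnikov and Toland \cite{PT} that a convex highest wave exists.

The proof starts from an idea of Frank, Lenzmann and Silvestre \cite{FLS}, which builds on the Hamiltonian identity of Cabr\'e and Sol\`a-Morales \cite{CS}. For a fractional Schr\"odinger operator with a monotone radial potential, they show that a decaying radial solution that vanishes at the origin is zero, whatever the Morse index. We find a nonlinear inequality of the same kind for the difference of two waves. The monotone quantity is the horizontal velocity on the free surface. This inequality suffices when $L = \infty$. For periodic waves we also need a weighted estimate that is sharp at zero amplitude.

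Section \ref{sec: positivity} collects the properties of a single wave. Section \ref{sec: difference} proves the inequality for two waves and settles the solitary and entire cases. Section \ref{sec: periodic} treats periodic waves. Section \ref{sec: final} completes the proofs of the theorem and the corollary and closes with some open questions.

\section{Positivity and the pressure} \label{sec: positivity}

Let $\omega$ be a wave, and on the top of $\Sigma$ set
\[
w = q^3 = \nu + \int_0^s \sin \theta, \qquad u = q \cos \theta, \qquad U = \frac{\cos \theta}{3w}.
\]
By \eqref{eq: Bernoulli} and the Cauchy--Riemann equations,
\begin{equation} \label{eq: top}
\theta_t = \tau_s = \frac{\sin \theta}{3w}, \qquad (q^2)_s = \frac{2 \sin \theta}{3q} \qquad \text{on } t = 0.
\end{equation}
We use the following standard fact several times.
\begin{enumerate}
\item[(H)] If a holomorphic function in $\Sigma$ has bounded imaginary part, then its real part is the Poisson integral of its boundary values.
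\end{enumerate}
Indeed, after a conformal map onto the disk, such a function lies in the Hardy space $H^2$.

\begin{lemma} \label{lem: Hardy}
We have $\theta > 0$ in $R = (0,L) \times (-d,0]$, and
\begin{equation} \label{eq: Hardy}
\int_0^L \frac{\sin \theta}{3w\theta}\, \chi(s)^2\, ds \le \int_R |\nabla \chi|^2 \qquad \forall \chi \in C^1_c(R).
\end{equation}
There is an absolute constant $c_0 > 0$ such that
\begin{equation} \label{eq: w bounds}
\max \set{\nu, c_0 s} \le w(s) \le \nu + s \qquad \text{for } 0 < s < \min \set{L,d}.
\end{equation}
\end{lemma}

\begin{proof}
The strong maximum principle gives $\theta > 0$ in the interior of $R$. At a zero of $\theta$ on the top we would have $\theta_t = 0$ by \eqref{eq: top}, contrary to Hopf's lemma. To get \eqref{eq: Hardy}, integrate $\nabla \theta \cdot \nabla (\chi^2/\theta) \le |\nabla \chi|^2$ by parts.

Now let $\chi$ be the dilate of a fixed bump function, supported in $(s/2,s) \times (-s,0]$ and nonzero on the top. Since $w$ increases and $\sin \theta/\theta \ge 2/\pi$, \eqref{eq: Hardy} gives $s/w(s) \le C$. The other bounds are immediate.
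\end{proof}

In the periodic case put $T_0 = 0$ and $T_n = \tanh nd$ for $n \ge 1$. By (i),
\[
\omega = b_0 - \sum_{n \ge 1} b_n\, \frac{\cos n(\zeta + id)}{\cosh nd}, \qquad b_n \in \R,
\]
where the quotient means $e^{-in\zeta}$ if $d = \infty$. Since $\theta$ is bounded, the series converges in $L^2$ on the top. There $\tau$ is monotone on $(0,\pi)$ and integrable, so an integration by parts gives
\begin{equation} \label{eq: Fourier}
\int_0^\pi \theta \sin ns\, ds = \frac{T_n}{n} \int_0^\pi \tau_s \sin ns\, ds.
\end{equation}
This says that $\theta = \cT \tau_s$, which is \eqref{eq: Nekrasov}.

\begin{lemma} \label{lem: infinity}
A solitary wave tends to a real constant $\frac13 \log w_\infty$ as $s \to \infty$, uniformly in $t$, and $3w_\infty \ge 1$. Every wave has $\nu < \nu_*$.
\end{lemma}

\begin{proof}
Consider a solitary wave, and suppose that $w(s_1) \ge 1$ for some $s_1$. For $s \ge s_1$ we have $\theta_t \le \theta/3$ on the top. The positive harmonic function
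\[
\Theta = (Ce^{-s} + \eps e^{s}) \sin (t + 6/5)
\]
satisfies $\Theta_t = \cot(6/5)\, \Theta > \Theta/3$ there. So $\theta/\Theta$ attains its maximum over $s \ge s_1$ at $s = s_1$. Letting $\eps \searrow 0$ shows that $\theta$ decays exponentially. Thus $w$ is bounded whether or not $s_1$ exists, and it has a limit $w_\infty$.

By elliptic estimates for \eqref{eq: top}, the translates of $\theta$ to infinity have subsequences that converge smoothly up to the boundary. Each limit is a bounded harmonic function that vanishes on the bottom, and on the top since $\int_0^\infty \sin \theta < \infty$. So it is zero, and $\omega \to \frac13 \log w_\infty$. Taking $\chi = (t+1)\, \chi_0(s/M)$ in \eqref{eq: Hardy}, with $\chi_0$ supported in $(1,2)$ and $M \to \infty$, gives $3w_\infty \ge 1$.

For the last assertion we may assume $\nu > 0$. Then $\tau_s < \theta/(3\nu)$ on $(0,L)$. In the periodic case, \eqref{eq: Fourier} with $n = 1$ gives $3\nu < T_1$. In the solitary case let $M = \max \theta$. Then $\theta \le M(t+1)$, so $M \le \theta_t < M/(3\nu)$ at a maximum point on the top.
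\end{proof}

The monotonicity in the next lemma is well known for smooth waves (see \cite{To2,Co}). We give the usual argument in a form that includes highest waves.

\begin{lemma} \label{lem: pressure}
The horizontal velocity $u$ is strictly increasing on $(0,L)$. In particular, $\theta < \pi/2$ and $U > 0$ there. If $\nu = 0$, then $u \ge c_1 q^2$ near $s = 0$ for some $c_1 > 0$.
\end{lemma}

\begin{proof}
Let $z' = e^{-\omega}$ and $y = \im z$, so that $y_s = -\sin \theta/q$ and $y_t = \cos \theta/q \ge 0$. The pressure
\[
P = -\frac12\, q^2 - \frac13\, y
\]
is superharmonic, nonconstant, even in $s$, and periodic if $L = \pi$. By \eqref{eq: top} we may choose the constant of integration so that $P = 0$ on the top away from the crests. Since $y_t \ge 0$,
\begin{equation} \label{eq: P lower}
P(s,t) \ge \frac12 \left(q(s,0)^2 - q(s,t)^2\right).
\end{equation}
So $\liminf P \ge 0$ at the crests as well.

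We claim that $P > 0$ in $\Sigma$. If $d < \infty$, then $P_t = -1/(3q) < 0$ on the bottom, so $P$ has no minimum there. For a periodic wave with $d = \infty$, $P \to \infty$ as $t \to -\infty$. For a solitary wave, $P$ tends to a positive multiple of $-t$ as $|s| \to \infty$. In these cases the minimum principle proves the claim. For an entire wave, (H) applied to $\omega - \frac13 \log (1 + i\zeta)$, together with \eqref{eq: w bounds}, gives $q^2 \le C(1 + |\zeta|)^{2/3}$. The claim then follows from \eqref{eq: P lower} and the Phragm\'en--Lindel\"of principle.

By Hopf's lemma, $P_t < 0$ on $(0,L)$. Comparison in a half-disk around the origin gives $P \ge c_2|t|$ near the origin, so $-P_t \ge c_2 > 0$ for small $s > 0$. Since $P_t = q^2 (\theta_s - U)$ on the top, \eqref{eq: top} gives
\[
u_s = q \sin \theta\, (U - \theta_s) = -\frac32\, P_t\, (q^2)_s.
\]
As $u \ge 0$, all the assertions follow.
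\end{proof}

\section{An inequality for the difference of two waves} \label{sec: difference}

We prove uniqueness and nondegeneracy together. In this section and the next we are in one of two situations.
\begin{enumerate}
\item[(A)] $\omega_1$ and $\omega_2$ are waves with the same $L$, $d$ and $\nu$. We set $W = \omega_1 - \omega_2$ and $\Psi(x) = 2 \sinh (x/2)$.
\item[(B)] $\omega_1 = \omega_2 = \omega$ is a periodic wave with $\nu > 0$, and $W$ is a linearized solution that vanishes at $0$. We set $\Psi(x) = x$.
\end{enumerate}
Write $W = \sigma + i\varphi$. The goal is to show that $W = 0$.

The function $W$ is bounded. In (A), $\varphi$ is bounded, and $\sigma$ is bounded on $\partial \Sigma$ by \eqref{eq: w bounds}, together with periodicity or Lemma \ref{lem: infinity}. So (H) applies. Define
\[
G = \Psi(W)^2, \qquad H(s,t) = \im \int_0^{s + it} G\, d\zeta.
\]
Then $H$ is harmonic, Lipschitz and even in $s$, with $H_s = \im G$ and $H_t = \re G$. Since $W$ is real on the imaginary axis,
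\begin{equation} \label{eq: axis}
H(0,t) = -\int_t^0 \Psi(\sigma(0,r))^2\, dr \le 0.
\end{equation}
If equality holds for some $t < 0$, then $W \equiv 0$.

On the free surface $H$ has the opposite sign. Put $\sigma_\pm = \max \set{\pm\sigma,0}$ and
\[
f_1(s) = \Psi(\sigma_-(s)), \qquad f_2(s) = \Psi(\sigma_+(s)).
\]
In (A), $f_j$ is positive exactly where $\omega_j$ is the slower of the two flows.

\begin{lemma} \label{lem: key}
For $0 < s < L$,
\[
H(s,0) \ge \frac{f_1^2}{U_1} + \frac{f_2^2}{U_2}.
\]
\end{lemma}

\begin{proof}
In (A), let
\[
E = \frac34\, \frac{(q_1^2 - q_2^2)^2}{u_j},
\]
where $j = 2$ if $q_1 \ge q_2$ and $j = 1$ otherwise. This function is locally Lipschitz on $(0,L)$. We claim that
\begin{equation} \label{eq: E}
E_s \le \im G = \frac{q_1^2 - q_2^2}{q_1 q_2}\, \sin (\theta_1 - \theta_2).
\end{equation}
Both sides vanish where $q_1 = q_2$, so by symmetry we may assume $q_1 > q_2$. Since $u_2$ is increasing and $\sin \theta_2 \ge 0$, \eqref{eq: top} gives
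\[
E_s \le \frac{q_1^2 - q_2^2}{q_2 \cos \theta_2} \left(\frac{\sin \theta_1}{q_1} - \frac{\sin \theta_2}{q_2}\right) \le \frac{q_1^2 - q_2^2}{q_1 q_2} \cdot \frac{\sin \theta_1 - \sin \theta_2}{\cos \theta_2}.
\]
Now \eqref{eq: E} follows from
\[
\cos \theta_2\, \sin (\theta_1 - \theta_2) = \sin \theta_1 - \sin \theta_2\, \cos (\theta_1 - \theta_2) \ge \sin \theta_1 - \sin \theta_2.
\]

Next, $E(s) \to 0$ as $s \searrow 0$. If $\nu > 0$, this holds because $q_1(0) = q_2(0) = u_j(0) > 0$. If $\nu = 0$, then $E \le Cs^{2/3}$ by \eqref{eq: w bounds} and Lemma \ref{lem: pressure}. Integrating \eqref{eq: E} gives $H(s,0) \ge E(s)$. Finally,
\[
E = \frac{(e^{2|\sigma|} - 1)^2}{4U_j} \ge \frac{\Psi(|\sigma|)^2}{U_j}.
\]

In (B), equation \eqref{eq: linearized} is equivalent to
\begin{equation} \label{eq: linearized 2}
(q^2 \sigma)_s = \frac{\varphi \cos \theta - \sigma \sin \theta}{3q}.
\end{equation}
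So $E = \sigma^2/U = 3(q^2\sigma)^2/u$ satisfies $E(0) = 0$ and $E_s \le 2\sigma\varphi - 2\sigma^2 \tan \theta \le \im G$.
\end{proof}

\begin{proposition} \label{prop: solitary}
In the solitary and entire cases, $W = 0$.
\end{proposition}

\begin{proof}
Consider the solitary case. By Lemma \ref{lem: infinity}, $W$ tends to a real number $\sigma_\infty$ as $s \to \infty$, and $\lim 1/U_j \ge 1$. So Lemma \ref{lem: key} gives
\[
\liminf_{s \to \infty} H(s,0) \ge \Psi(\sigma_\infty)^2.
\]
Since $G$ is real on the bottom, $H$ is constant there. Hence
\[
H(s,0) = H(0,-1) + \int_{-1}^0 \re G(s + it)\, dt \to H(0,-1) + \Psi(\sigma_\infty)^2.
\]
Thus $H(0,-1) \ge 0$, and $W = 0$ by \eqref{eq: axis}.

In the entire case $H(s,0) \ge 0$, so $H + \|G\|_\infty |t|$ is a nonnegative harmonic function in the half-plane. By the Herglotz representation,
\[
\int_0^\infty \frac{H(s,0)}{1 + s^2}\, ds < \infty, \qquad H = \widetilde H + \gamma t, \qquad \gamma = \lim_{t \to -\infty} \frac{H(0,t)}{t},
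\]
where $\widetilde H \ge 0$ is the Poisson integral of $H(\cdot,0)$. Lemma \ref{lem: key} and \eqref{eq: w bounds} give $H(s,0) \ge 3c_0 s\, \sigma^2$, so $\int_1^\infty \sigma^2\, ds/s < \infty$. For every $M \ge 1$, the Cauchy--Schwarz inequality gives
\[
|\sigma(0,t)| \le \frac2\pi \int_0^\infty \frac{|t|\, |\sigma(s)|}{s^2 + t^2}\, ds \le \frac{CM}{|t|} + \left(\int_M^\infty \frac{\sigma^2}{s}\, ds\right)^{1/2}.
\]
Hence $\sigma(0,t) \to 0$ as $t \to -\infty$, and $\gamma = 0$ by \eqref{eq: axis}. So $H \ge 0$, and again $W = 0$ by \eqref{eq: axis}.
\end{proof}

\section{A weighted estimate for periodic waves} \label{sec: periodic}

Throughout this section $L = \pi$. Let $\cS$ be the operator that takes the values on the top of the real part of a bounded holomorphic function satisfying (i) to its values on the bottom, and let $p$ be the Poisson kernel at depth $d$:
\[
\cS \cos ns = \frac{\cos ns}{\cosh nd}, \qquad p(s) = \frac{\sinh d}{\cosh d - \cos s} = 1 + 2 \sum_{n \ge 1} e^{-nd} \cos ns.
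\]
If $d = \infty$, then $\cS f$ is the mean of $f$ and $p = 1$. By reflection in the bottom and the maximum principle, $\cS$ has a positive kernel. Also $\cS 1 = 1$.

\begin{lemma} \label{lem: Green}
We have
\[
\int_0^\pi \frac{H(s,0)}{1 - \cos s}\, ds \le \int_0^\pi p \left[(\cS f_1)^2 + (\cS f_2)^2\right] ds < \infty.
\]
\end{lemma}

\begin{proof}
Suppose $d < \infty$ and write $G = \sum_{n \ge 0} G_n \cos n(\zeta + id)$, with $G_n$ real and bounded. Then
\[
H = \text{const} + G_0 t + \sum_{n \ge 1} \frac{G_n}{n}\, \sinh n(t + d)\, \cos ns.
\]
Let $\widetilde H$ be the bounded harmonic extension of $H(\cdot,0)$ to the whole lower half-plane. Since $\sinh n(t + d) - e^{nt} \sinh nd = e^{-nd} \sinh nt$,
\[
H - \widetilde H = G_0 t + \sum_{n \ge 1} \frac{G_n}{n}\, e^{-nd} \sinh nt\, \cos ns.
\]
Evaluating at $(0,-\delta)$ and using \eqref{eq: axis} gives
\[
\frac1\pi \int_0^\pi \frac{H(s,0) \sinh \delta}{\cosh \delta - \cos s}\, ds = \widetilde H(0,-\delta) \le \delta \sum_{n \ge 0} G_n e^{-nd} + o(\delta).
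\]
Divide by $\delta$ and let $\delta \searrow 0$. Since $H(\cdot,0) \ge 0$, Fatou's lemma gives
\[
\int_0^\pi \frac{H(s,0)}{1 - \cos s}\, ds \le \int_0^\pi p(s)\, G(s - id)\, ds = \int_0^\pi p\, \Psi(\cS\sigma)^2\, ds.
\]
If $d = \infty$, then $H - \widetilde H = \Psi(\cS\sigma)^2\, t$, and the same bound follows.

The function $x \mapsto \Psi(x_+)$ is convex. So Jensen's inequality gives $\Psi((\cS\sigma)_+) \le \cS f_2$ and $\Psi((\cS\sigma)_-) \le \cS f_1$. As $\Psi$ is odd and the $f_j$ are bounded, the lemma follows.
\end{proof}

It remains to estimate $\int p\, (\cS f_j)^2$ in terms of the single wave $\omega_j$. We do this by comparison with the operator $\cT$. The decreasing function $F(\lambda) = \tanh (d\sqrt\lambda)/\sqrt\lambda$ has the representation
\[
F(\lambda) = \int_0^\infty \frac{dm(a)}{\lambda + a^2},
\]
where $m = \frac2d \sum_{l \ge 0} \delta_{(l + 1/2)\pi/d}$ if $d < \infty$, and $dm = \frac2\pi\, da$ if $d = \infty$. Let $D$ be $-d^2/ds^2$ on $(0,\pi)$ with Dirichlet conditions. Let $N$ be the same operator with a Dirichlet condition at $0$ and a Neumann condition at $\pi$. Then
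\begin{equation} \label{eq: resolvents}
\cT = \int (D + a^2)^{-1}\, dm(a), \qquad \cK := F\left(N + \tfrac34\right) = \int \left(N + \tfrac34 + a^2\right)^{-1} dm(a).
\end{equation}
Both operators have positive symmetric kernels, which we use to apply them to any nonnegative function.

\begin{lemma} \label{lem: spectral}
If $v \in L^2(0,\pi)$ and $f = v \sin (s/2)$, then
\[
\int_0^\pi p\, (\cS f)^2\, ds \le \frac12 \int_0^\pi v\, \cK v\, ds.
\]
\end{lemma}

\begin{proof}
For $n \ge l \ge 0$ and $d < \infty$,
\[
\frac1\pi \int_0^\pi p\, (\cS \cos ns)\, (\cS \cos ls)\, ds = \frac{e^{-(n + l)d} + e^{-(n - l)d}}{2 \cosh nd\, \cosh ld} = 1 - T_n.
\]
The value is also $1 - T_n$ when $d = \infty$. Write $v = \sum_{n \ge 0} v_n \sin (n + \frac12)s$, so that $f = \frac12 \sum v_n \left(\cos ns - \cos (n+1)s\right)$. The cross terms cancel, and
\[
\int_0^\pi p\, (\cS f)^2\, ds = \frac\pi4 \sum_{n \ge 0} (T_{n+1} - T_n)\, v_n^2.
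\]
On the other hand, $\frac12 \int v\, \cK v = \frac\pi4 \sum F(n^2 + n + 1)\, v_n^2$. Since $T_n$ is a concave sequence with $T_0 = 0$,
\[
T_{n+1} - T_n \le \frac{T_{n+1}}{n + 1} = F((n+1)^2) \le F(n^2 + n + 1). \qedhere
\]
\end{proof}

\begin{lemma} \label{lem: comparison}
Let $k \ge 0$ be nonincreasing on $(0,\pi)$, and define $h$ by $\cT (k \sin s) = h \sin s$. Then $h$ is nonincreasing and
\[
\cK \left(k \sin \frac s2\right) \le h \sin \frac s2.
\]
\end{lemma}

\begin{proof}
By monotone convergence we may assume that $k$ is smooth and constant near $0$ and $\pi$. By \eqref{eq: resolvents} it is enough to treat one value of $a$. Write $(D + a^2)^{-1} (k \sin s) = j \sin s$. Then $j$ is smooth and even about both endpoints, and
\[
-j'' - 2 \cot s\; j' + (1 + a^2)\, j = k.
\]
The derivative $\ell = j'$ vanishes at the endpoints and satisfies
\[
-\ell'' - 2 \cot s\; \ell' + \left(2 \csc^2 s + 1 + a^2\right) \ell = k' \le 0.
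\]
It cannot have a positive maximum, so $j' \le 0$. The function $j \sin (s/2)$ satisfies the boundary conditions of $N$. Since $\cot (s/2) - 2 \cot s = \tan (s/2)$,
\[
\left(N + \tfrac34 + a^2\right) \left(j \sin \frac s2\right) = \left(k - j' \tan \frac s2\right) \sin \frac s2 \ge k \sin \frac s2.
\]
Applying the positive operator $(N + \frac34 + a^2)^{-1}$ finishes the proof.
\end{proof}

If $\tau_s/\sin s$ were known to be nonincreasing, we could take it as $k$ in the next lemma. We use a monotone minorant instead.

\begin{lemma} \label{lem: supersolution}
For every periodic wave there is a positive nonincreasing function $k$ on $(0,\pi)$ such that the function $h$ of Lemma \ref{lem: comparison} satisfies $Uh < k$ on $(0,\pi)$.
\end{lemma}

\begin{proof}
Let
\[
k(s) = \min \set{\frac{\pi}{6\, (1 - \cos s)},\ \inf_{0 < r \le s} \frac{\tau_s(r)}{\sin r}}.
\]
Since $\theta = \cT \tau_s$ and $\tau_s > 0$, \eqref{eq: resolvents} gives
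\begin{equation} \label{eq: interior}
\theta \ge c_3 \sin s \quad \text{on } (0,\pi)
\end{equation}
for some $c_3 > 0$. So $k$ is positive by \eqref{eq: top}.

The operator $\cT$ is the Neumann-to-Dirichlet map on the top of $R$, with zero values on the rest of the boundary. By the maximum principle its kernel increases with $d$. The sine coefficients of $\cot (s/2)$ all equal $2$, so for $d = \infty$ we have $\cT \cot (s/2) = 2 \sum n^{-1} \sin ns = \pi - s$. From $k \sin s \le \tau_s$ and $k \sin s \le \frac\pi6 \cot (s/2)$ we therefore get
\[
h \sin s \le \min \set{\theta,\ \frac\pi6\, (\pi - s)}.
\]

Fix $s \in (0,\pi)$, and put $\alpha = h(s) > 0$ and $x = x(r) = \alpha \sin r$. Since $h$ is nonincreasing,
\begin{equation} \label{eq: x}
x \le \theta(r) < \frac\pi2, \qquad x \le \frac\pi6\, (\pi - r), \qquad w'(r) \ge \sin x \qquad \text{for } 0 < r \le s.
\end{equation}
In particular $w(s) \ge \frac2\pi\, \alpha\, (1 - \cos s)$, so
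\begin{equation} \label{eq: first}
\alpha\, U(s) < \frac{\alpha}{3w(s)} \le \frac{\pi}{6\, (1 - \cos s)}.
\end{equation}

We claim that
\[
\Phi(r) = \frac{\alpha}{3w(r)}\, \frac{\sin x}{x}
\]
is nonincreasing on $(0,s]$. This is clear for $r \le \pi/2$, where $x$ increases. For $r > \pi/2$, \eqref{eq: x} gives
\[
(\log \Phi)' \le \sin x \left[-\frac1w + \frac{\sin x - x \cos x}{x \sin^2 x}\, \alpha\, |\cos r|\right].
\]
Here $\alpha\, |\cos r| = x \cot (\pi - r) \le \pi/6$. Also $x \le \pi^2/12 < 1$, so
\[
\frac{\sin x - x \cos x}{x \sin^2 x} \le \frac{x^2}{3 \sin^2 x} \le \frac13 \left(\frac65\right)^2 < \frac12.
\]
Finally, $w \le \nu + \pi < 7/2$ by Lemma \ref{lem: infinity}. Since $\pi/12 < 2/7$, the bracket is negative, and the claim is proved.

For $0 < r \le s$ we now have
\[
\frac{\tau_s(r)}{\sin r} = \frac{\sin \theta(r)}{3w(r) \sin r} \ge \Phi(r) \ge \Phi(s) \ge \frac{\alpha}{3w(s)}\, \frac{\sin \theta(s)}{\theta(s)} > \alpha\, U(s).
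\]
Together with \eqref{eq: first}, this gives $k(s) > h(s)\, U(s)$.
\end{proof}

\begin{proposition} \label{prop: periodic}
In the periodic case, $W = 0$ in both situations {\em (A)} and {\em (B)}.
\end{proposition}

\begin{proof}
Let $k_j$ and $h_j$ be given by Lemma \ref{lem: supersolution} for the wave $\omega_j$, and put $\rho = k_j \sin (s/2)$. Multiply the inequality
\[
2\, v(s)\, v(r) \le v(s)^2\, \frac{\rho(r)}{\rho(s)} + v(r)^2\, \frac{\rho(s)}{\rho(r)}
\]
by the kernel of $\cK$ and integrate. By Lemma \ref{lem: comparison},
\[
\int_0^\pi v\, \cK v\, ds \le \int_0^\pi \frac{\cK \rho}{\rho}\, v^2\, ds \le \int_0^\pi \frac{h_j}{k_j}\, v^2\, ds.
\]
Apply this and Lemma \ref{lem: spectral} to $v = \chi_{\set{s > \eps}}\, f_j/\sin (s/2)$, and let $\eps \searrow 0$. Monotone convergence gives
\[
\int_0^\pi p\, (\cS f_j)^2\, ds \le \int_0^\pi \frac{h_j}{k_j}\, \frac{f_j^2}{1 - \cos s}\, ds.
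\]
Lemmas \ref{lem: key} and \ref{lem: Green} now give
\[
\sum_{j=1}^2 \int_0^\pi \frac{1}{U_j}\, \frac{f_j^2}{1 - \cos s}\, ds \le \sum_{j=1}^2 \int_0^\pi \frac{h_j}{k_j}\, \frac{f_j^2}{1 - \cos s}\, ds,
\]
and show that the left side is finite. Since $h_j/k_j < 1/U_j$, both $f_1$ and $f_2$ vanish. So $\sigma = 0$ on the top, and $W = 0$.
\end{proof}

\section{Proof of the main theorem and the approach to the highest wave} \label{sec: final}

We quote the classical existence theorem in our normalization.

\begin{proposition}[Keady and Norbury \cite{KN}, Amick and Toland \cite{AT1,AT2}] \label{prop: existence}
In the periodic and solitary cases, there is a wave with crest parameter $\nu$ for every $\nu \in (0,\nu_*)$.
\end{proposition}

\begin{lemma} \label{lem: compactness}
Let $\omega_j$ be waves with fixed $L$ and $d$ and with crest parameters $\nu_j$.

a) If $\nu_j \to \nu < \infty$, then a subsequence converges. The limit is a wave with crest parameter $\nu$ if $\nu < \nu_*$, and is the constant $\frac13 \log \nu_*$ if $\nu = \nu_*$.

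b) If $\eps_j \searrow 0$ and $\nu_j/\eps_j \to \nu < \infty$, then a subsequence of $\omega_j(\eps_j \zeta) - \frac13 \log \eps_j$ converges to an entire wave with crest parameter $\nu$.

The convergence is locally smooth up to the boundary, except at the crests when $\nu = 0$.
\end{lemma}

\begin{proof}
The rescaling in b) preserves \eqref{eq: top} and \eqref{eq: w bounds}, with $L$ and $d$ replaced by $L/\eps_j$ and $d/\eps_j$. So we treat both parts together. The functions $w_j$ are $1$-Lipschitz, and a subsequence converges locally uniformly to a function $w$ that satisfies \eqref{eq: w bounds}. The $\theta_j$ are bounded harmonic functions. Where $w > 0$, elliptic estimates for \eqref{eq: top} and $w_j' = \sin \theta_j$ bound all their derivatives. Since $\tau_j = \frac13 \log w_j$ on the top, a subsequence of $\omega_j$ converges as stated. If $\nu = 0$, then (H) shows that the limit $q$ tends to $0$ at the crests.

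Thus the limit is a wave unless $\theta \equiv 0$, in which case $w \equiv \nu$. By \eqref{eq: w bounds}, this is impossible if the limit has $L = d = \infty$, or if $\nu = 0$. Otherwise we pass to the limit in \eqref{eq: Hardy} and get
\[
\frac{1}{3\nu} \int_0^L \chi(s)^2\, ds \le \int_R |\nabla \chi|^2.
\]
By separation of variables this forces $\nu \ge \nu_*$. Conversely, no wave has $\nu \ge \nu_*$, by Lemma \ref{lem: infinity}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Uniqueness follows from Propositions \ref{prop: solitary} and \ref{prop: periodic}, and the restriction $\nu < \nu_*$ from Lemma \ref{lem: infinity}. Periodic and solitary waves exist by Proposition \ref{prop: existence} and, for $\nu = 0$, by Lemma \ref{lem: compactness} a). Entire waves then exist for all $\nu \ge 0$ by Lemma \ref{lem: compactness} b). This proves a). Part b) follows from Lemma \ref{lem: compactness} a) and uniqueness.

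Nondegeneracy is situation (B) of Proposition \ref{prop: periodic}. For the rest of c), let $Y$ be the space of odd $2\pi$-periodic $C^1$ functions, and write \eqref{eq: Nekrasov} as
\[
\cF(\theta,\nu) := \theta - \frac13\, \cT\, \frac{d}{ds} \log \left(\nu + \int_0^s \sin \theta\right) = 0.
\]
Near $(\theta_\nu,\nu)$, the map $\cF$ is analytic from $Y \times \R$ to $Y$. Since $\cT$ maps odd periodic $C^{1/2}$ functions into $C^{1,1/2}$, the derivative $\partial_\theta \cF$ is a compact perturbation of the identity.

Let $\varphi$ be in its kernel, and put $\sigma = (3w)^{-1} \int_0^s \varphi \cos \theta$. Then $\varphi = \cT \sigma_s$. So $\sigma$ and $\varphi$ are smooth, and $\sigma + i\varphi$ is the trace of a linearized solution with $\sigma(0) = 0$. Hence $\varphi = 0$, and $\partial_\theta \cF$ is invertible. By the implicit function theorem, the nearby zeros of $\cF$ form an analytic graph over $\nu$. They define waves, because the conditions $\theta < \pi/2$ and $\inf_{(0,\pi)} \theta/\sin s > 0$, which hold by Lemma \ref{lem: pressure} and \eqref{eq: interior}, are open in $Y$. By uniqueness this graph is that of $\nu \mapsto \theta_\nu$.
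\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: main}]
Part b) follows from Lemma \ref{lem: compactness} b) and the uniqueness of entire waves. Plotnikov and Toland \cite{PT} construct a periodic wave with $d = \infty$ and $\nu = 0$ whose profile is convex between crests. It is the only such highest wave by Theorem \ref{thm: main}, which proves c).

For a), take $L = \pi$, $d = \infty$ and $0 < \nu < \nu_*$. By nondegeneracy, the linearized solutions form a one-dimensional space, spanned by $\partial_\nu \omega_\nu$. We put the linearized problem in the self-adjoint form used in \cite{Pl,BDT}. Let $z$ and $y$ be as in Lemma \ref{lem: pressure}, so that $y = -\frac32 q^2$ on the top. Given a linearized solution $W$, let $a \in \R$ be its limit as $t \to -\infty$. The primitives of $(a - W)\, z'$ are bounded and periodic. By \eqref{eq: linearized 2}, exactly one of them, $\xi$, satisfies $\xi(-\bar\zeta) = -\overline{\xi(\zeta)}$ and
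\begin{equation} \label{eq: xi}
3q^2 \sigma + \im \xi - ay = 0 \quad \text{on } t = 0.
\end{equation}
Write $\xi = Xz'$, so that $W = a - X' + \omega' X$, and let $\eta$ be the trace of $\im X$ on the top. It is even and periodic, and $\re X' = \Lambda \eta$ there, where $\Lambda \cos ns = n \cos ns$. The terms containing $\re X$ in \eqref{eq: xi} cancel by \eqref{eq: top}, and \eqref{eq: xi} becomes
\begin{equation} \label{eq: Plotnikov}
\cL_\nu \eta := \Lambda \eta - (U - \theta_s)\, \eta = \frac32\, a.
\end{equation}
These steps are reversible. So the even periodic solutions $(\eta,a)$ of \eqref{eq: Plotnikov} also form a one-dimensional space. It is spanned by a pair $(\eta_\nu,a_\nu)$ that is continuous in $\nu$, with $a_\nu = c'(\nu)/c(\nu)$.

The operator $\cL_\nu$ is self-adjoint and bounded below on even periodic functions, with compact resolvent. Let $n(\nu)$ be the number of its negative eigenvalues. We check that $n(\nu) \to \infty$ as $\nu \searrow 0$. By Lemma \ref{lem: compactness} b) and uniqueness, the blow-ups of $\omega_0$ converge to $\frac13 \log (i\zeta/2)$. So the highest wave satisfies $s\, (U - \theta_s) \to 1/\sqrt3$ as $s \searrow 0$. Take a radial cutoff in the half-plane that equals $1$ for $2\delta_1 < |\zeta| < \delta_2/2$ and is supported in $\delta_1 < |\zeta| < \delta_2$. It can be chosen with Dirichlet energy below an absolute constant. For small $\delta_2$, the potential term is at least a positive multiple of $\log (\delta_2/4\delta_1)$. The form $\int \eta\, \Lambda \eta$ is at most the energy of any extension of $\eta$. So the traces of such cutoffs, with disjoint supports and $\delta_2/\delta_1$ large, span spaces of any finite dimension on which the quadratic form of the highest wave is negative definite. By Theorem \ref{thm: main} b), each of these spaces remains negative for small $\nu > 0$.

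Now suppose that $\cL_{\nu_0}$ has a kernel. Then $a_{\nu_0} = 0$, and the kernel is spanned by $\eta_{\nu_0}$. Moreover $\int \eta_{\nu_0} \ne 0$, since otherwise the Fredholm alternative would give a second solution of \eqref{eq: Plotnikov}, with $a = 1$. For $\nu$ near $\nu_0$, let $\lambda_\nu$ be the simple eigenvalue near $0$, and let $e_\nu$ be a continuous choice of eigenfunction with $e_{\nu_0} = \eta_{\nu_0}$. By \eqref{eq: Plotnikov},
\[
\lambda_\nu \int \eta_\nu\, e_\nu = \frac32\, a_\nu \int e_\nu.
\]
So $\lambda_\nu$ is $c'(\nu)$ times a continuous function that does not vanish.

If $c'$ vanished identically, $n(\nu)$ would therefore be constant. So the analytic function $c'$ has isolated zeros. The number $n(\nu)$ is constant between consecutive zeros, and it has the same value on both sides of a zero unless $c'$ changes sign there. Since $n(\nu) \to \infty$, the function $c'$ changes sign infinitely often as $\nu \searrow 0$.
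\end{proof}

We have not shown that the steepness of $\omega_\nu$ is monotone in $\nu$, or that the highest waves of finite depth are convex. By Theorem \ref{thm: main}, it would now be enough to prove either property along one connected family of waves. It would also be interesting to have a version of Lemma \ref{lem: key} that does not use complex analysis. Such an inequality might apply to waves with vorticity, and to two-phase problems like the one in \cite{JP1}.

\end{document}
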